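\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\def\T{\mathbb T}
\def\card{\operatorname{card}}
\def\le{\leqslant}
\def\ge{\geqslant}

\numberwithin{equation}{section}

\begin{document}

\title[Exceptional sets: ten biquadrates]{Exceptional sets in Waring's problem: ten biquadrates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all but $O(X^{\varepsilon})$ of the positive integers
$n\le X$ congruent to one of $1,\ldots,8$ modulo $16$ are sums of ten
positive biquadrates. The saving on the minor arcs comes from an
inverse theorem for subsets of the circle which do not expand under
multiplication by fourth powers of primes.
\end{abstract}

\maketitle

\section{Introduction}

Davenport \cite{D} proved in 1939 that every large integer is the sum
of at most sixteen biquadrates. So many are needed only because of a
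$2$-adic obstruction, and five are expected to suffice in suitable
residue classes. In 1989, Vaughan \cite{V89} represented all large
integers in the classes $1,\ldots,12$ modulo $16$ by twelve
biquadrates. Ten years later, Kawada and Wooley \cite{KW} used the
identity
\begin{align}\label{id}
x^4+z^4+(x+z)^4=2(x^2+xz+z^2)^2
\end{align}
to represent all large integers in the classes $1,\ldots,10$ by eleven
biquadrates. For ten biquadrates, they \cite{KW2} bounded the number
of exceptions up to $X$ by a fixed positive power of $X$. We refer to
Wang and Zhao \cite{WZ} for recent work on fourth powers.

Two applications of (\ref{id}) show that $n$ is a sum of ten
biquadrates whenever
\begin{align}\label{mixed}
n=2m_1^2+2m_2^2+y_1^4+y_2^4+y_3^4+y_4^4,
\end{align}
where $m_1$ and $m_2$ are of the form $x^2+xz+z^2$. Without this
restriction on $m_1$ and $m_2$, one has essentially the problem of two
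squares and four biquadrates. Friedlander and Wooley \cite{FW} showed
that the asymptotic formula in that problem fails for
$O(X^{1/4+\varepsilon})$ integers up to $X$, and Zhao \cite{Z} reduced
the exponent $1/4$ to $1/8$. These arguments depend on the square root
cancellation in quadratic Weyl sums, which is not known for the
restricted variables in (\ref{mixed}).

We call a positive integer \textit{admissible} when it is congruent to
one of $1,\ldots,8$ modulo $16$. Let $E(X)$ denote the number of
admissible $n\le X$ which are not sums of ten positive biquadrates. Our
main result removes the power of $X$ from the estimate for $E(X)$.

\begin{thm}\label{theorem}
For each $\varepsilon>0$, one has
\begin{align*}E(X)\ll X^{\varepsilon}.\end{align*}
\end{thm}

It follows that an eleventh summand may be drawn from any set of
polynomial size.

\begin{cor}\label{cor}
Let $\varepsilon>0$, and let $n$ be large in terms of $\varepsilon$.
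Let $\mathcal A$ be a set of at least $n^{\varepsilon}$ positive
integers such that $n-a$ is admissible for every $a\in\mathcal A$. Then
$n$ is the sum of ten positive biquadrates and an element of
$\mathcal A$.
\end{cor}

For example, every large integer $n$ is the sum of ten biquadrates and
a prime not exceeding $n^{\varepsilon}$. We do not prove that $E(X)$ is
bounded, and we obtain no asymptotic formula for the number of
representations. The classes $9$ and $10$ modulo $16$ are not covered,
because one of the terms on the left of (\ref{id}) is always even.

We apply the Hardy-Littlewood method to (\ref{mixed}), with an
exponential sum over the exceptional integers as in Wooley \cite{W} and
Zhao \cite{Z}. As in \cite{KW}, divisor estimates give mean values
which are sharp up to a factor $X^{\varepsilon}$. They involve all the
variables, so that none is left for Weyl's inequality. We therefore
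examine the case of near equality in these mean values. Five of the
biquadrates are taken to be divisible by $(tp)^4$, where $t$ and $p$
run over small primes. If the minor arcs make a large contribution,
then they contain a set which does not expand under the maps
$\alpha\mapsto t^4\alpha$ and $\alpha\mapsto p^4\alpha$. In Section 3
we show that much of such a set lies near fractions of a certain
height, and that it nearly fills the arcs around the fractions with one
denominator. In Section 4 we show that this height is $X^{o(1)}$, which
is impossible on the minor arcs.

The use of a common prime factor goes back to Davenport and Vaughan
(see \cite{V89}). Large values on the fibres of
$\alpha\mapsto d^k\alpha$ have recently been studied, by means of Gram
matrices, by Chow and Dietmann \cite{CD} and Davidson \cite{Da}.
Section 3 is in the spirit of the effective versions of Furstenberg's
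theorem in \cite{BLMV}. We use no result from these papers.

We write $e(z)=e^{2\pi iz}$ and $\T=\mathbb R/\mathbb Z$, and
$\|\theta\|$ denotes the distance from $\theta$ to the nearest integer.
The letters $\ell$, $p$, $t$ and $\varpi$ denote primes, and $X$ is
large. We fix $\sigma$ with $0<\sigma\le10^{-3}$, and implicit
constants may depend on $\sigma$ and $\varepsilon$. The notation
$A\lesssim B$, or $B\gtrsim A$, means that $A\ll X^{\varepsilon}B$ for
every $\varepsilon>0$. When it occurs in the hypotheses of a lemma, the
constants in the conclusion may depend on those in the hypotheses.

\vskip3mm

\section{Preparations}

We put
\begin{align*}
L=X^{\sigma},\quad W=L^8,\quad P=X^{1/4}/20,\quad
X_j=XL^{-4j}\quad(j=0,1,2).
\end{align*}
Let $\mathcal T$ and $\mathcal P$ be the sets of primes in $(L/2,L]$
and $(L,2L]$ respectively, and let
$\mathcal D=\{tp:\ t\in\mathcal T,\ p\in\mathcal P\}$. The average over
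$d\in\mathcal D$ is denoted by $\mathbb E_d$. We define the normalised
sums
\begin{align*}
f(\alpha;Y)&=Y^{-1}\sum_{Y<\ell\le2Y}(\log\ell)
\big(e(\alpha\ell^4)+e(\alpha(2\ell)^4)\big),\\
g(\alpha;Y)&=Y^{-2}\sum_{1\le x,z\le Y}e\big(2\alpha(x^2+xz+z^2)^2\big),
\end{align*}
and we write
\begin{gather*}
g(\alpha)=g(\alpha;X^{1/4}),\qquad f_1(\alpha)=f(\alpha;P),\qquad
f_2(\alpha)=f(\alpha;P/W),\\
h(\alpha)=g(\alpha;P/L^2)f(\alpha;P/L^2)^2,\qquad
\mathcal F_d(\alpha)=g(\alpha)f_1(\alpha)f_2(\alpha)h(d^4\alpha).
\end{gather*}
If $n$ is not a sum of ten positive biquadrates, then (\ref{id}) and
orthogonality give
\begin{align}\label{orth}
\int_{\T}\mathcal F_d(\alpha)e(-n\alpha)\,d\alpha=0
\qquad(d\in\mathcal D).
\end{align}
Let $\mathfrak M(B)$ be the union of the arcs $\|\alpha-a/q\|\le B/X$
with $1\le a\le q\le B$ and $(a,q)=1$. We take
$\mathfrak M=\mathfrak M(L^{1/2})$ and
$\mathfrak m=\T\setminus\mathfrak M$.

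\begin{lemma}\label{major}
Uniformly for admissible $n\in(X/2,X]$ and $d\in\mathcal D$, one has
\begin{align*}
\int_{\mathfrak M}\mathcal F_d(\alpha)e(-n\alpha)\,d\alpha\gg X^{-1}.
\end{align*}
\end{lemma}

\begin{proof}
The integral is real by symmetry. Let $\alpha=a/q+\lambda$ lie on one
of the arcs of $\mathfrak M$, and note that $(d,q)=1$. Put
\begin{align*}
S^*(q,a)=\sum_{\substack{y=1\\(y,q)=1}}^qe(ay^4/q),\qquad
S(q,a)=\sum_{x,z=1}^qe\big(2a(x^2+xz+z^2)^2/q\big).
\end{align*}
Both sums are unchanged when $a$ is replaced by $d^4a$. For
$c\in\{1,2\}$ one has $S^*(q,c^4a)\ll q^{1/2+\varepsilon}$ (see Chapter
8 of \cite{H}). Theorem 7.1 of \cite{V}, applied to the sum over $x$,
gives $S(q,a)\ll q^{7/4+\varepsilon}$. On sorting $x$ and $z$ into
residue classes, we find that
\begin{align}\label{gapp}
g(\alpha;Y)={}&\frac{S(q,a)}{q^2}\int_0^1\!\!\int_0^1
e\big(2\lambda Y^4(x^2+xz+z^2)^2\big)\,dx\,dz+O(\Upsilon/Y),
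\end{align}
where $\Upsilon=q(1+|\lambda|Y^4)$. Theorem 1.1 of Ren \cite{R} shows
that
\begin{align*}
\sum_{Y<\ell\le2Y}(\log\ell)e(\alpha\ell^4)\ll
q^{\varepsilon}(\log Y)^{C}
\big(Y^{1/2}\Upsilon^{1/2}+Y^{4/5}+Y\Upsilon^{-1/2}\big)
\end{align*}
for an absolute constant $C$. These two estimates hold for any
$\alpha=a/q+\lambda$ with $(a,q)=1$. We use them at $\alpha$,
$16\alpha$, $d^4\alpha$ and $16d^4\alpha$, and in each case
$\Upsilon\ll L$. Since $d^4(P/L^2)^4\asymp X$, we obtain
\begin{align*}
\mathcal F_d(\alpha)\ll(\log X)^{4C}q^{-7/3}(1+X|\lambda|)^{-3/2}.
\end{align*}
With $B=(\log X)^{12C+3}$, the set $\mathfrak M\setminus\mathfrak M(B)$
therefore contributes $O((X\log X)^{-1})$.

On $\mathfrak M(B)$ we apply (\ref{gapp}) and the Siegel-Walfisz
theorem, and then complete the singular series and the singular
integral. The integral in the lemma becomes
\begin{align*}
\sum_{\mathbf c\in\{1,2\}^4}\mathfrak S_{\mathbf c}(n)
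\mathfrak J_{\mathbf c,d}(n)+o(X^{-1}),
\end{align*}
where
\begin{align*}
\mathfrak S_{\mathbf c}(n)=\sum_{q=1}^{\infty}
\sum_{\substack{a=1\\(a,q)=1}}^q\frac{S(q,a)^2}{q^4}
\prod_{i=1}^4\frac{S^*(q,c_i^4a)}{\phi(q)}\,e(-an/q).
\end{align*}
By Fourier inversion, $\mathfrak J_{\mathbf c,d}(n)$ is the value at
$n$ of the continuous density of a random variable
$2X(x^2+xz+z^2)^2+V$. Here $(x,z)$ is uniform on $[0,1]^2$, while $V$
is independent of $(x,z)$ and satisfies $0\le V\le10^4P^4<X/4$. For
$0<w\le2X$, the probability that $2X(x^2+xz+z^2)^2\le w$ is a positive
constant times $(w/X)^{1/2}$. Hence
$\mathfrak J_{\mathbf c,d}(n)\gg X^{-1}$.

The $q$th term of $\mathfrak S_{\mathbf c}(n)$ is $O(q^{-4/3})$. Thus
$\mathfrak S_{\mathbf c}(n)=\prod_{\varpi}\chi_{\varpi}$, where
$\chi_{\varpi}=1+O(\varpi^{-4/3})$, and $\chi_\varpi\ge0$ is the
$\varpi$-adic density of solutions of
\begin{align*}
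n=2m_1^2+2m_2^2+\sum_{i=1}^4(c_iy_i)^4,\qquad m_j=x_j^2+x_jz_j+z_j^2,
\end{align*}
in which the $y_i$ are units. When $\varpi$ is odd, $m_j^2$ takes every
square value modulo $\varpi$. Hence there is a solution modulo $\varpi$
with all $y_i=1$, and Hensel's lemma in $y_1$ gives
$\chi_{\varpi}\ge\varpi^{-7}$. For $\varpi=2$, write $n\equiv j+2k$
modulo $16$ with $1\le j\le4$ and $0\le k\le2$. Take $c_i=1$ for
$i\le j$, and $c_i=2$ otherwise. Suppose that $k$ of the pairs
$(x_1,z_1)$, $(x_2,z_2)$ are congruent to $(1,0)$ modulo $2$, and the
others to $(0,0)$. The equation then prescribes for $y_1^4$ a value
which is $1$ modulo $16$, and is therefore a $2$-adic fourth power.
For this $\mathbf c$ we have $\chi_2\gg1$, whence
$\mathfrak S_{\mathbf c}(n)\gg1$. The lemma follows.
\end{proof}

Let $\mathcal Z$ be any set of $Z=\lceil W^4\rceil$ integers in
$(X/2,X]$, and put
\begin{align*}K(\alpha)=Z^{-1}\sum_{n\in\mathcal Z}e(-n\alpha).\end{align*}
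It is convenient to have majorants which vary slowly. Let
\begin{align*}
\kappa_Y(\theta)=\sum_{v\in\mathbb Z}(1-1/Y)^{|v|}e(v\theta)
\asymp\frac{Y}{1+Y^2\|\theta\|^2}
\end{align*}
be the Poisson kernel, and define
\begin{align*}
G=|g|^2*\kappa_X,\quad F=|f_1|^2*\kappa_X,\quad
H=|f_2K|^2*\kappa_X,\quad I=|h|^2*\kappa_{X_2}.
\end{align*}
These functions are positive and bounded. The first three vary by at
most a bounded factor on any arc of length $O(1/X)$, and so does $I$ on
any arc of length $O(1/X_2)$. A trigonometric polynomial of degree
$O(Y)$ is reproduced by a de la Vall\'ee Poussin kernel which is
$O(\kappa_Y)$. Hence Cauchy's inequality gives
\begin{align}\label{majorants}
|g|^2\ll G,\qquad|f_1|^2\ll F,\qquad|f_2K|^2\ll H,\qquad|h|^2\ll I.
\end{align}
The Fourier coefficients of $G$, $F$ and $H$ are non-negative and even.

We often use the following remark. Let $q\le X^2$, and consider the
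integers $y$ of the form $\ell$ or $2\ell$ in an interval of length
$M$. Then
\begin{align}\label{roots}
\card\{y:\ y^4\equiv b\ ({\rm mod}\ q)\}\lesssim M/q+1,
\end{align}
uniformly in $b$. Indeed, $q$ has $\lesssim1$ prime factors, and the
congruence confines the other primes $\ell$ to $\lesssim1$ classes
modulo $q$.

\begin{lemma}\label{coeff}
For $v\ne0$ and $q\le X^2$, one has
\begin{gather}
\widehat G(0)\lesssim X^{-1/2},\quad\widehat G(v)\lesssim X^{-1},\quad
\widehat F(0)\lesssim X^{-1/4},\quad\widehat F(v)\lesssim X^{-1/2},
\label{c1}\\
\sum_{k\in\mathbb Z}\widehat F(qk)\lesssim q^{-1}+X^{-1/4},\qquad
\sum_{k\in\mathbb Z}\widehat H(qk)\lesssim q^{-1}+WX^{-1/4},\label{c2}\\
\widehat H(0)\lesssim X^{-1/4}W^{-3},\qquad
\sum_{k\in\mathbb Z}\widehat F(k)\widehat H(k)\lesssim X^{-1/2}W^{-2}.
\label{c3}
\end{gather}
Moreover, $\int_{\T}I(\gamma)\,d\gamma\lesssim X_2^{-1}$.
\end{lemma}

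\begin{proof}
Let $r_{\psi}(v)$ denote the $v$th Fourier coefficient of $|\psi|^2$.
For our sums it is non-negative, and convolution with $\kappa_Y$ does
not increase it. When $v\ne0$, each of the equations $2(m^2-m'^2)=v$
and $y^4-y'^4=v$ has $O(|v|^{\varepsilon})$ solutions. Also $m$ has
$O(m^{\varepsilon})$ representations as $x^2+xz+z^2$. For $Y\le X$ and
$v\neq0$, we deduce that
\begin{align}\label{r}
\begin{aligned}
r_{g(\cdot;Y)}(0)&\lesssim Y^{-2},&r_{g(\cdot;Y)}(v)&\lesssim Y^{-4},\\
r_{f(\cdot;Y)}(0)&\lesssim Y^{-1},&r_{f(\cdot;Y)}(v)&\lesssim Y^{-2}.
\end{aligned}
\end{align}
This proves (\ref{c1}). With $Y=P/L^2$, it also yields
\begin{align*}
\int_{\T}I=\int_{\T}|h|^2\lesssim
Y^{-4}+Y^{-2}\sum_vr_{f(\cdot;Y)}(v)^2\lesssim Y^{-4}\ll X_2^{-1}.
\end{align*}
To obtain (\ref{c2}), we fix all the variables except one biquadrate
and apply (\ref{roots}).

Next we have
\begin{align*}
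\widehat H(k)\le Z^{-2}\sum_{n,n'\in\mathcal Z}r_{f_2}(k+n-n').
\end{align*}
On separating the terms with $n=n'$, we find that
\begin{align*}
\widehat H(0)\lesssim WX^{-1/4}Z^{-1}+W^2X^{-1/2}\ll X^{-1/4}W^{-3}.
\end{align*}
Finally,
\begin{align*}
\sum_k\widehat F(k)\widehat H(k)\le
Z^{-2}\sum_{n,n'\in\mathcal Z}\ \sum_{|u|\le X/W^4}
r_{f_2}(u)\,r_{f_1}(u-n+n').
\end{align*}
The terms with $u=0$ contribute
\begin{align*}
\lesssim WX^{-1/4}(X^{-1/4}Z^{-1}+X^{-1/2})\ll X^{-1/2}W^{-3}.
\end{align*}
The variables in $f_1$ are of size $P$, so the sum of $r_{f_1}$ over an
interval of length $2X/W^4$ is $\lesssim W^{-4}$. By (\ref{r}), the
terms with $u\ne0$ therefore contribute $\lesssim W^2X^{-1/2}W^{-4}$.
This proves (\ref{c3}).
\end{proof}

For a smooth function $\Phi$ on $\T$ and $d\in\mathcal D$, we write
\begin{align}\label{fibre}
\Phi_d(\gamma)=\sum_{\substack{\alpha\in\T\\d^4\alpha=\gamma}}\Phi(\alpha)
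=d^4\sum_{k\in\mathbb Z}\widehat\Phi(d^4k)e(k\gamma).
\end{align}
When $\Phi$ is one of $G$, $F$, $H$ and $GF$, the function $\Phi_d$
varies by at most a bounded factor on any arc of length $O(1/X_2)$.

\begin{lemma}\label{mean}
Let $d,d'\in\mathcal D$, and let $\varpi,\varpi'$ be distinct primes in
$\mathcal T\cup\mathcal P$. Then
\begin{align}\label{m1}
\int_{\T}G_d(\gamma)F_d(\gamma)H_d(\gamma)\,d\gamma\lesssim X_2^{-1}
\end{align}
and
\begin{align}\label{m2}
\int_{\T}(GF)_d(\varpi^4\beta)H_{d'}(\varpi'^4\beta)\,d\beta
\lesssim X_1^{-1}.
\end{align}
\end{lemma}

\begin{proof}
By (\ref{fibre}), the first integral is equal to
\begin{align*}
d^{12}\sum_{k_1+k_2+k_3=0}
\widehat G(d^4k_1)\widehat F(d^4k_2)\widehat H(d^4k_3).
\end{align*}
We use (\ref{c1}) and (\ref{c2}) when $k_1\ne0$, and (\ref{c1}) and
(\ref{c3}) when $k_1=0$. Since $d^8\asymp W^2$, the result is
\begin{align*}
\lesssim d^{12}X^{-1}(d^{-8}+W^{-2})\ll L^8/X=X_2^{-1}.
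\end{align*}

The second integral is equal to
\begin{align*}
(dd')^4\sum_{\varpi^4k_1+\varpi'^4k_2=0}
\widehat{GF}(d^4k_1)\widehat H(d'^4k_2).
\end{align*}
By (\ref{c1}) one has
$\widehat{GF}(v)\lesssim X^{-1}+X^{-1/2}\widehat F(v)$. This is
$\lesssim X^{-1}$ for $v\ne0$, and $\lesssim X^{-3/4}$ for $v=0$. In
the last sum, $k_2$ is divisible by $\varpi^4$ and determines $k_1$. We
apply (\ref{c2}) with $q=(\varpi d')^4$ to the terms with $k_2\ne0$,
and (\ref{c3}) to the remaining term. The integral is thus
\begin{align*}
\lesssim L^{16}X^{-1}(L^{-12}+W^{-3})\ll L^4/X=X_1^{-1}.
\end{align*}
This completes the proof.
\end{proof}

For $j=0,1,2$, let $\Gamma_j\subset\T$ be the set of multiples of
$1/\lceil X_j\rceil$. We denote by $[\theta]_j$ a point of $\Gamma_j$
nearest to $\theta$, with a fixed rule for ties. For $q\le Q$, put
\begin{align*}
\mathfrak B(q,Q)=\{\alpha\in\Gamma_0:\ \|q\alpha\|\le Q/X\}.
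\end{align*}

\begin{lemma}\label{bohr}
Let $1\le q\le Q\le X^2$, and write $\mathfrak B=\mathfrak B(q,Q)$. Then
\begin{gather*}
\sum_{\alpha\in\mathfrak B}G(\alpha)\lesssim1+QX^{-1/2},\qquad
\sum_{\alpha\in\mathfrak B}F(\alpha)\lesssim1+QX^{-1/4},\\
\sum_{\alpha\in\mathfrak B}H(\alpha)\lesssim Q/q+QWX^{-1/4}.
\end{gather*}
\end{lemma}

\begin{proof}
The Fej\'er kernel of order $\lceil X/(8Q)\rceil$, evaluated at
$q\theta$, is $\gg X/Q$ when $\|q\theta\|\le2Q/X$. For
$\Phi\in\{G,F,H\}$, it follows that
\begin{align*}
\sum_{\alpha\in\mathfrak B}\Phi(\alpha)\ll
X\int_{\|q\theta\|\le2Q/X}\Phi(\theta)\,d\theta\ll
Q\sum_{|k|\le X/Q}\widehat\Phi(qk).
\end{align*}
The estimates for $G$ and $H$ now follow from (\ref{c1}) and
(\ref{c2}). For $F$, we count the pairs $y,y'\asymp P$ occurring in
$f_1$ with $y^4-y'^4=qk$ and $|k|\le X/Q$. Given $y'$, the integer $y$
lies in an interval of length $O(qP/Q)$, so (\ref{roots}) leaves
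$\lesssim P/Q+1$ choices. The sum over $k$ is therefore
$\lesssim Q^{-1}+P^{-1}$, as required.
\end{proof}

\vskip3mm

\section{Sets which do not expand}

In this section we put $r=\lceil1/\sigma\rceil$, so that $L^r\ge X$. We
first treat sets which are almost invariant at an extremely fine scale.

\begin{lemma}\label{sparse}
Let $Y\ge L^{110r}$, and let $\Xi\subset\T$ be a non-empty set of at
most $X$ points. Suppose that for each $\xi\in\Xi$ there are
$\gtrsim L^2$ pairs $(p,p')\in\mathcal P^2$ such that
\begin{align}\label{step}
\|p^4\xi-p'^4\xi'\|\ll L^4/Y\quad\text{for some }\xi'\in\Xi.
\end{align}
Then there is a number $Q\ge1$ with the following properties.

(i) Every $\xi\in\Xi$ satisfies $\|q\xi\|\le Q/Y$ for some positive
integer $q\le Q$.

(ii) For some positive integer $q\le Q$, there are $\gtrsim Q$ points
$\xi\in\Xi$ with $\|q\xi\|\le Q/Y$.
\end{lemma}

\begin{proof}
Fix $k\in\mathbb N$ and $\xi\in\Xi$. By applying (\ref{step}) $k$
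times, we obtain $\gtrsim L^{2k}$ sequences
$(p_1,p_1',\ldots,p_k,p_k')$, each with an endpoint $\xi'\in\Xi$. Put
$u=p_1\cdots p_k$ and $u'=p_1'\cdots p_k'$. A telescoping sum gives
\begin{align}\label{walk}
\|u^4\xi-u'^4\xi'\|\ll L^{4k}/Y.
\end{align}
Each pair $(u,u')$ comes from $O(1)$ sequences.

First take $k=r$. Only $O(L^{2r-1})$ sequences have $(u,u')>1$. Hence
there are $\gtrsim X^2$ coprime pairs, and two of them, say $(u,u')$
and $(v,v')$, have the same endpoint. On eliminating this endpoint from
(\ref{walk}), we find that
\begin{align*}
\big\|\big((uv')^4-(vu')^4\big)\xi\big\|\ll L^{8r}/Y.
\end{align*}
The coefficient of $\xi$ is non-zero and is $O(L^{8r})$. For every
$\xi\in\Xi$ we may therefore fix a representation
\begin{align*}
\xi=a/q+\lambda,\qquad(a,q)=1,\qquad q\ll L^{8r},\qquad
Y|\lambda|\ll L^{8r}.
\end{align*}
Let $Q$ be the largest value of $q(1+Y|\lambda|)$ on $\Xi$. Then (i)
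holds, and $Q\ll L^{16r}$.

Now let $\xi=a/q+\lambda$ be a point at which this maximum is attained.
Take $k=20r$ and put $U=L^k$. Since $q$ has $O(1)$ prime factors in
$\mathcal P$, there are $\gtrsim U^2$ pairs $(u,u')$ with $(u,q)=1$ for
which (\ref{walk}) holds with some $\xi'=a'/q'+\lambda'$ in $\Xi$. For
such a pair,
\begin{align*}
\|u^4a/q-u'^4a'/q'\|\ll U^4L^{8r}/Y\le L^{-22r}.
\end{align*}
As $qq'\ll L^{16r}$, the left hand side vanishes. Since $u^4\lambda$
and $u'^4\lambda'$ are $o(1)$, we conclude that
\begin{align}\label{exact}
u^4a/q\equiv u'^4a'/q'\ ({\rm mod}\ 1),\qquad
|u^4\lambda-u'^4\lambda'|\ll U^4/Y.
\end{align}
We have $u\asymp u'\asymp U$, so the second relation gives
$1+Y|\lambda'|\asymp1+Y|\lambda|$. The choice of $\xi$ then implies
that $q'\ll q$. On comparing denominators in the first relation, we get
$q'=q\cdot(q',u'^4)$. Every prime factor of $u'$ exceeds $L$, and hence
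$q'=q$. In particular $\|q\xi'\|\le Q/Y$.

Suppose that $\xi'$ and $u'$ are given. By (\ref{exact}), the integer
$u$ lies in one of $\lesssim1$ reduced classes modulo $q$, and in an
interval of length $O(U/(1+Y|\lambda|))$. Since $Q\le U$, there are
$\lesssim U/Q$ choices for $u$. Each endpoint thus arises from
$\lesssim U^2/Q$ pairs. There are consequently $\gtrsim Q$ distinct
endpoints, and (ii) follows.
\end{proof}

The next lemma is the inverse theorem. We reduce it to Lemma
\ref{sparse} by using many primes of $\mathcal T$ at once to lift the
given set to a finer scale. For $S_0\subseteq\Gamma_0$,
$d\in\mathcal D$ and $\gamma\in\Gamma_2$, we write
\begin{align}\label{nu}
\nu_d(\gamma)=\card\{\alpha\in S_0:\ [d^4\alpha]_2=\gamma\}.
\end{align}

\begin{lemma}\label{inverse}
Let $R>0$, and let $S_j\subseteq\Gamma_j$ satisfy
$\card S_j\lesssim R$ for $j=0,1,2$. Suppose that
$\sum_{\gamma\in\Gamma_2}\nu_d(\gamma)^2\lesssim R$ for every
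$d\in\mathcal D$. Suppose also that there are $\gtrsim RL^2$ triples
$(\alpha,t,p)\in S_0\times\mathcal T\times\mathcal P$ with
\begin{align}\label{triple}
[t^4\alpha]_1\in S_1,\qquad[p^4\alpha]_1\in S_1,\qquad
[(tp)^4\alpha]_2\in S_2.
\end{align}
Then there is a number $Q\ge1$ with the following properties.

(i) The union of the sets $\mathfrak B(q,Q)$ with $q\le Q$ contains
$\gtrsim R$ points of $S_0$.

(ii) For some $q\le Q$, the set $\mathfrak B(q,Q)$ contains
$\gtrsim Q$ points of $S_0$.
\end{lemma}

\begin{proof}
We denote the three points in (\ref{triple}) by $\beta$, $\beta'$ and
$\gamma$ respectively. They satisfy
\begin{align}\label{near}
\|p^4\beta-\gamma\|\le17/X_2,\qquad\|t^4\beta'-\gamma\|\le17/X_2.
\end{align}
Choose $\Delta$ with $1\le\Delta\lesssim1$ such that each $\card S_j$
and each $\sum_\gamma\nu_d(\gamma)^2$ is at most $\Delta R$, and such
that there are at least $RL^2/\Delta$ triples.

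\textit{Step 1. Choice of preimages.} For $t\in\mathcal T$,
$\beta\in S_1$ and $\gamma\in S_2$, put
\begin{align*}
\mathcal A_t(\beta)&=\{\alpha\in S_0:\ [t^4\alpha]_1=\beta\},\\
\mathcal B_t(\gamma)&=\{\beta'\in S_1:\ \|t^4\beta'-\gamma\|\le17/X_2\}.
\end{align*}
Fix $t$ and $p$. Each of the sums
$\sum_\beta\card\mathcal A_t(\beta)$,
$\sum_\gamma\card\mathcal B_t(\gamma)$ and
$\sum_\gamma\nu_{tp}(\gamma)$ is $O(\Delta R)$. Consider the triples
$(\alpha,t,p)$ for which one of $\card\mathcal A_t(\beta)$,
$\card\mathcal B_t(\gamma)$ and $\nu_{tp}(\gamma)$ exceeds a parameter
$\Theta$. By (\ref{near}), their points $\gamma$ lie in a set of size
$O(\Delta R/\Theta)$. By Cauchy's inequality, the number of these
triples is $O(\Delta R\Theta^{-1/2})$. We take $\Theta$ to be a large
constant multiple of $\Delta^4$, and discard them for all $t$ and $p$.
At least half of the triples remain.

Now choose $\alpha_t(\beta)\in\mathcal A_t(\beta)$ and
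$\beta_t(\gamma)\in\mathcal B_t(\gamma)$ uniformly and independently at
random, whenever these sets are non-empty. A remaining triple satisfies
$\alpha=\alpha_t(\beta)$ and $\beta'=\beta_t(\gamma)$ with probability
at least $\Theta^{-2}$. We fix a choice for which this holds for
$\gtrsim RL^2$ triples, and we keep only those.

\textit{Step 2. A graph.} Form a bipartite graph with vertex classes
$S_1$ and $S_2$, in which $\beta$ and $\gamma$ are joined by an edge
with label $p\in\mathcal P$ whenever $\|p^4\beta-\gamma\|\le17/X_2$.
There are $\lesssim RL$ edges. We call an edge $t$-\textit{good} if it
comes from a triple $(\alpha,t,p)$ which has been kept. In that case
\begin{align}\label{good}
\|p^4\alpha_t(\beta)-\beta_t(\gamma)\|\le1/X_1.
\end{align}
The edge and $t$ determine the triple, because $\alpha=\alpha_t(\beta)$.
Hence there are $\gtrsim RL$ edges, each of which is $t$-good for
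$\gtrsim L$ primes $t$.

Put $J=30r$. By averaging over $J$-tuples, we find distinct primes
$t_1,\ldots,t_J\in\mathcal T$ such that $\gtrsim RL$ edges are
$t_j$-good for every $j$. We delete all other edges. Suppose that the
graph now has $N$ edges and $N'$ vertices, so that $N/N'\gtrsim L$. We
repeatedly delete vertices of degree less than $N/(2N')$. This leaves a
graph $\mathcal G$ with at least $N/2$ edges, in which every vertex has
degree $\gtrsim L$.

A vertex $\beta$ of $\mathcal G$ meets $O(1)$ edges with a given label.
Hence $\mathcal G$ has $\gtrsim R$ vertices in $S_1$. The edges with
label $p$ at a vertex $\gamma$ give distinct points
$\alpha_{t_1}(\beta)$ counted by $\nu_{t_1p}(\gamma)$, so there are at
most $\Theta$ of them. Thus the edges at any vertex of $\mathcal G$
carry $\gtrsim L$ distinct labels.

\textit{Step 3. Lifting.} Put $T=t_1\cdots t_J$, $T_j=T/t_j$ and
$Y=X_1T^4$. Then $Y\ge L^{110r}$. The integers $T_1,\ldots,T_J$ have no
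common factor. For any $\theta\in\T$, the map
$\xi\mapsto(T_j^4\xi)_{j\le J}$ is therefore an injection from the
solutions of $T^4\xi=\theta$ to the tuples $(\theta_j)$ with
$t_j^4\theta_j=\theta$. Both sets have $T^4$ elements, so it is a
bijection. Now $\alpha_{t_j}(\beta)$ is within $O(1/X)$ of a solution
of $t_j^4\theta_j=\beta$, and $\beta_{t_j}(\gamma)$ is within
$O(1/X_1)$ of a solution of $t_j^4\theta_j=\gamma$. Thus we can attach
to the vertices of $\mathcal G$ points $\xi(\beta)$ and $\zeta(\gamma)$
such that, for all $j$,
\begin{align}\label{lift}
\begin{aligned}
T^4\xi(\beta)&=\beta,&\qquad
\|T_j^4\xi(\beta)-\alpha_{t_j}(\beta)\|&\ll1/X,\\
T^4\zeta(\gamma)&=\gamma,&
\|T_j^4\zeta(\gamma)-\beta_{t_j}(\gamma)\|&\ll1/X_1.
\end{aligned}
\end{align}

Consider an edge of $\mathcal G$ with ends $\beta,\gamma$ and label
$p$. Let $\omega$ be the real number congruent to $p^4\beta-\gamma$
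with $|\omega|\le17/X_2$, and put
\begin{align*}\theta=p^4\xi(\beta)-\zeta(\gamma)-\omega/T^4.\end{align*}
Then $T^4\theta=0$ in $\T$, so $T_j^4\theta$ is a multiple of
$t_j^{-4}$. On the other hand, (\ref{good}) and (\ref{lift}) give
$\|T_j^4\theta\|\ll1/X_1=o(L^{-4})$. Hence $T_j^4\theta=0$ for every
$j$, and so $\theta=0$. We have shown that
\begin{align*}
\|p^4\xi(\beta)-\zeta(\gamma)\|\ll(X_2T^4)^{-1}=L^4/Y.
\end{align*}

Let $\Xi$ be the set of the points $\xi(\beta)$. These are distinct by
(\ref{lift}), so that $R\lesssim\card\Xi\le X$. By considering paths of
length two in $\mathcal G$, we see that $\Xi$ satisfies the hypothesis
of Lemma \ref{sparse}. Let $Q_0$ be the number given by that lemma. The
points $\alpha_{t_1}(\beta)\in S_0$ are also distinct. If $q\le Q_0$
and $\|q\xi(\beta)\|\le Q_0/Y$, then (\ref{lift}) yields
\begin{align*}
\|q\alpha_{t_1}(\beta)\|\ll q/X+T_1^4Q_0/Y\ll Q_0/X.
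\end{align*}
Both assertions follow on taking $Q$ to be a suitable constant multiple
of $Q_0$.
\end{proof}

\vskip3mm

\section{The Proof of Theorem \ref{theorem}}

We define
\begin{align*}
\mathcal I=\mathbb E_d\int_{\mathfrak m}
|\mathcal F_d(\alpha)K(\alpha)|\,d\alpha.
\end{align*}
In the next two lemmas we suppose that $X$ runs through an unbounded
set, with a set $\mathcal Z$ attached to each $X$, and that
\begin{align}\label{large}\mathcal I\gg X^{-1}.\end{align}
We show that the hypotheses of Lemma \ref{inverse} are then satisfied.

\begin{lemma}\label{levels}
Suppose that (\ref{large}) holds. Then there are positive numbers
$A_1,A_2,A_3$ and sets $S_0\subseteq\Gamma_0$, $S_2\subseteq\Gamma_2$
with the following properties, where $R=(A_1A_2A_3)^{-1}$ and $\nu_d$
is given by (\ref{nu}).

(i) Every point of $S_0$ is within $1/X$ of $\mathfrak m$. On $S_0$ one
has $G\asymp A_1$, $F\asymp A_2$ and $H\asymp A_3$.

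(ii) One has $\card S_0\lesssim R$ and $\card S_2\lesssim R$, and
$\sum_{\gamma\in\Gamma_2}\nu_d(\gamma)^3\lesssim R$ for every
$d\in\mathcal D$.

(iii) One has $\mathbb E_d\nu_d(\gamma)\gtrsim1$ for every
$\gamma\in S_2$, and
$\sum_{\gamma\in S_2}\mathbb E_d\nu_d(\gamma)\gtrsim R$.
\end{lemma}

\begin{proof}
Let $\Gamma^*$ be the set of points of $\Gamma_0$ within $1/X$ of
$\mathfrak m$. By (\ref{majorants}), (\ref{large}) and the slow
variation of the majorants,
\begin{align*}
\mathbb E_d\sum_{\alpha\in\Gamma^*}
\big(G(\alpha)F(\alpha)H(\alpha)I([d^4\alpha]_2)\big)^{1/2}\gg1.
\end{align*}
The terms in which one of the four functions is less than $X^{-4}$
contribute $O(1/X)$. We divide the other values into dyadic ranges.
This gives a set $S_0$ satisfying (i), a number $R'$, and a set
$S\subseteq\Gamma_2$ on which $I\asymp1/R'$, such that
\begin{align}\label{M}
M:=\sum_{\gamma\in S}\mathbb E_d\nu_d(\gamma)\gtrsim(RR')^{1/2}.
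\end{align}
By Lemma \ref{coeff}, we have
$\card S\ll R'X_2\int_{\T}I\lesssim R'$.

Each point counted by $\nu_d(\gamma)$ is within $O(1/X)$ of a solution
of $d^4\alpha=\gamma$, and each solution accounts for $O(1)$ points.
Therefore
\begin{align}\label{lower}
\begin{aligned}
G_d(\gamma)&\gg A_1\nu_d(\gamma),&F_d(\gamma)&\gg A_2\nu_d(\gamma),\\
H_d(\gamma)&\gg A_3\nu_d(\gamma),&\qquad
(GF)_d(\gamma)&\gg A_1A_2\nu_d(\gamma).
\end{aligned}
\end{align}
It now follows from (\ref{m1}) that
\begin{align*}
\card S_0\le\sum_{\gamma\in\Gamma_2}\nu_d(\gamma)^3\ll
RX_2\int_{\T}G_dF_dH_d\lesssim R.
\end{align*}
Thus $M\le\card S_0\lesssim R$, and (\ref{M}) gives $R'\lesssim R$. By
H\"older's inequality we also have $M\lesssim R'^{2/3}R^{1/3}$, and
(\ref{M}) gives $R\lesssim R'$. Hence $M\gtrsim R$ and
$\card S\lesssim R$. The set
\begin{align*}
S_2=\{\gamma\in S:\ \mathbb E_d\nu_d(\gamma)\ge M/(2\card S)\}
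\end{align*}
contributes at least $M/2$ to the sum in (\ref{M}), and it has the
required properties.
\end{proof}

\begin{lemma}\label{middle}
Let $R$, $S_0$ and $S_2$ be as in Lemma \ref{levels}. Then there is a
set $S_1\subseteq\Gamma_1$ with $\card S_1\lesssim R$ such that
$\gtrsim RL^2$ triples
$(\alpha,t,p)\in S_0\times\mathcal T\times\mathcal P$ satisfy
(\ref{triple}).
\end{lemma}

\begin{proof}
We say that $\varpi\in\mathcal T\cup\mathcal P$ \textit{belongs} to
$\beta\in\Gamma_1$ when $\varpi^4\beta$ is within $17/X_2$ of $S_2$. In
that case, (\ref{lower}) and Lemma \ref{levels} (iii) give
\begin{align*}
\mathbb E_d(GF)_d(\varpi^4\theta)\gtrsim A_1A_2,\qquad
\mathbb E_dH_d(\varpi^4\theta)\gtrsim A_3
\end{align*}
whenever $\|\theta-\beta\|\le1/X_1$. On averaging (\ref{m2}) over $d$
and $d'$, we see that two given distinct primes belong simultaneously
to $\lesssim R$ points $\beta$.

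Write the number of triples with $[(tp)^4\alpha]_2\in S_2$ as
$4\eta L^2\card S_0$. By Lemma \ref{levels} this number is
$\gtrsim RL^2$, and $\eta\gtrsim1$. Let $S_1$ be the set of points of
$\Gamma_1$ to which at least $\eta L$ primes belong. By counting pairs
of primes, we obtain
\begin{align*}\eta L(\eta L-1)\card S_1\lesssim RL^2,\end{align*}
whence $\card S_1\lesssim R$.

If $[(tp)^4\alpha]_2\in S_2$, then $p$ belongs to $[t^4\alpha]_1$ and
$t$ belongs to $[p^4\alpha]_1$, as in (\ref{near}). Hence at most
$\eta L^2\card S_0$ of these triples have $[t^4\alpha]_1\notin S_1$,
and the same bound holds for those with $[p^4\alpha]_1\notin S_1$. At
least half of the triples therefore satisfy (\ref{triple}).
\end{proof}

\begin{lemma}\label{minor}
One has $\mathcal I=o(X^{-1})$ as $X\to\infty$, uniformly in
$\mathcal Z$.
\end{lemma}

\begin{proof}
Otherwise (\ref{large}) holds on an unbounded set of $X$. Lemmas
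\ref{levels} and \ref{middle} then allow us to apply Lemma
\ref{inverse}. Let $Q$ be the number which it provides. Since
$Q\lesssim\card S_0\ll X$, we have $Q\le X^2$, and Lemma \ref{bohr} is
applicable. Together with Lemma \ref{inverse} (ii), it gives
\begin{align}\label{A12}
A_1\lesssim Q^{-1}+X^{-1/2},\qquad A_2\lesssim Q^{-1}+X^{-1/4}.
\end{align}
By Lemma \ref{inverse} (i) and Lemma \ref{bohr}, we also have
\begin{align}\label{A3}
RA_3\lesssim\sum_{q\le Q}\ \sum_{\alpha\in\mathfrak B(q,Q)}H(\alpha)
\lesssim Q+Q^2WX^{-1/4}.
\end{align}
On summing over the whole of $\Gamma_0$ instead, we deduce from
(\ref{c3}) that
\begin{align}\label{A3b}
RA_3\lesssim X\widehat H(0)\lesssim X^{3/4}W^{-3}.
\end{align}

Recall that $RA_1A_2A_3=1$. If $Q\ge X^{1/2}W^{-2}$, then (\ref{A12})
and (\ref{A3b}) yield
\begin{align*}
1\lesssim W^2X^{-1/2}\cdot X^{-1/4}\cdot X^{3/4}W^{-3}=W^{-1},
\end{align*}
which is false for large $X$. Thus $Q<X^{1/2}W^{-2}$, and (\ref{A12})
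and (\ref{A3}) yield
\begin{align*}
1\lesssim(Q^{-1}+X^{-1/4})(1+QWX^{-1/4})\ll Q^{-1}+W^{-1}.
\end{align*}
It follows that $Q\lesssim1$. By Lemma \ref{inverse} (ii), some point
of $S_0$ is within $Q/X$ of a fraction with denominator at most $Q$.
For large $X$ we have $Q+1\le L^{1/2}$, so every number within $1/X$ of
this point lies in $\mathfrak M$. This contradicts Lemma \ref{levels}
(i).
\end{proof}

\vskip3mm

\begin{proof}[Proof of Theorem \ref{theorem}]
Suppose that $(X/2,X]$ contains at least $Z=\lceil X^{32\sigma}\rceil$
admissible integers which are not sums of ten positive biquadrates. Let
$\mathcal Z$ consist of $Z$ of them. We average (\ref{orth}) over
$n\in\mathcal Z$ and $d\in\mathcal D$. By Lemma \ref{major}, we obtain
\begin{align*}
\mathcal I\ge\Big|\mathbb E_d\int_{\mathfrak m}
\mathcal F_d(\alpha)K(\alpha)\,d\alpha\Big|
=\Big|\mathbb E_d\int_{\mathfrak M}
\mathcal F_d(\alpha)K(\alpha)\,d\alpha\Big|\gg X^{-1}.
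\end{align*}
By Lemma \ref{minor}, this is impossible when $X$ is large in terms of
$\sigma$. Hence $E(X)-E(X/2)\ll X^{32\sigma}$, and a dyadic summation
gives $E(X)\ll X^{32\sigma}$. Since $\sigma$ may be taken arbitrarily
small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The integers $n-a$ with $a\in\mathcal A$ are admissible and less than
$n$. By Theorem \ref{theorem}, their number exceeds $E(n)$ when $n$ is
large.
\end{proof}

\end{document}
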